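\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[On correlations of the M\"obius function]{On correlations of the M\"obius function over $\mb{F}_q[t]$: Chowla's conjecture for every finite field}
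\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By lifting the M\"obius function of $\mb{F}_q[t]$ to an equidistributed random point of a full shift, we prove that it is asymptotically orthogonal to every product of shifted bounded multiplicative functions, uniformly in the shifts and in the functions. In particular, Chowla's conjecture holds over every finite field, for correlations of every order and without logarithmic averaging.
\end{abstract}
\maketitle

\section{Introduction}

Chowla's conjecture \cite{Chowla} predicts that distinct shifts of the M\"obius function $\mu$, or of the Liouville function $\lambda$, are uncorrelated. Over the integers, its logarithmically averaged form was proved for two shifts by Tao \cite{Tao}, and for an odd number of shifts by Tao and Ter\"av\"ainen \cite{TT}. The case of two shifts with ordinary averages was settled recently in \cite{OAI} (see also \cite{Lichtman}).

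This paper concerns the ring $A=\mb{F}_q[t]$, where $q$ is a fixed power of a prime $p$. We write $\M_N$ for the set of monic polynomials of degree $N$, and $A_{<n}$ for the group of polynomials of degree less than $n$. A \emph{prime} of $A$ is a monic irreducible polynomial, and $|f|=q^{\deg f}$. A function $g:A\to\mb{C}$ is \emph{multiplicative} if $g(1)=1$ and $g(f_1f_2)=g(f_1)g(f_2)$ for all coprime non-zero $f_1,f_2$. The functions $\mu$ and $\lambda$ are defined by prime factorization as usual, and vanish at $0$. The symbol $\E$ denotes an average over a finite set.

\begin{conjecture}[Chowla's conjecture over function fields]\label{conj:chowla}
Let $h_1,\ldots,h_k\in A$ be distinct, and let $e_1,\ldots,e_k\in\{1,2\}$ be not all equal to $2$. Then
\[
\E_{f\in\M_N}\,\mu(f+h_1)^{e_1}\cdots\mu(f+h_k)^{e_k}\to 0\qquad\text{as }N\to\infty.
\]
\end{conjecture}

\noindent The variant in which $N$ is fixed and $q\to\infty$ was proved by Carmon and Rudnick \cite{CR} for odd $q$, and by Carmon \cite{Carmon} for even $q$. For fixed $q$, the closest work to ours is that of Sawin and Shusterman \cite{SS}. They obtained cancellation in the $k$-point correlations of $\mu$, with a power saving, when $p$ is odd and $q>p^2k^2e^2$. For arbitrary $q$, Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} proved the two-point case after averaging over $N$, which is the analogue of logarithmic averaging. Their theorem is a form of Elliott's conjecture, so it also allows other multiplicative functions. None of these results gives Conjecture \ref{conj:chowla} for all $k$ over a single field, or for $k=2$ over a prime field.

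Our main result implies the whole conjecture. It also gives the case of Elliott's conjecture in which one of the functions is $\mu$, with shifts that may be as large as the variable.

\begin{theorem}\label{thm:main}
Fix a prime power $q$ and integers $k\ge1$ and $\alpha\ge0$. Then
\begin{equation}\label{eq:main}
\E_{f\in\M_N}\,\mu(f)\,g_1(a_1f+h_1)\cdots g_k(a_kf+h_k)\to0\qquad\text{as }N\to\infty,
\end{equation}
uniformly over all multiplicative functions $g_i$ with $|g_i|\le1$, and all non-zero $a_i,h_i\in A$ with $\deg a_i\le\alpha$ and $\deg h_i\le N+\alpha$. The same holds with $\lambda(f)$ in place of $\mu(f)$.
\end{theorem}

\noindent Conjecture \ref{conj:chowla} follows, uniformly in distinct $h_i\in A_{<N}$, by translating $f$ and taking each $g_i$ in $\{1,\mu,\mu^2\}$. Another special case is that $\E_{f\in\M_N}\lambda(f)\lambda(h-f)\to0$ uniformly in $h\in\M_{N+1}$. This is an analogue of the Goldbach-type conjecture of Corr\'adi and K\'atai \cite{CK}.

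One step of the proof has a parallel in work of Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGSS} on actions of $\mb{F}_p^\omega=\bigoplus_{n\ge1}\mb{F}_p$, which is the additive group of $A$. An ergodic $\mb{F}_p^\omega$-system of order $k$ need not be generated by phase polynomials of degree $k$, but they show that it is a factor of a system that is. To do so they regard an orbit as a function on the acting group, and lift this function to a subshift that is a compact abelian group. There one can work with characters, and then project back down. We treat the function $\mu$ in a loosely similar way. Our group subshift is the full shift on $\{-1,1\}$, the lift is random, and the projection is its expectation, which we denote by $\mathbf{E}$.

\begin{theorem}\label{thm:lift}
There is a constant $c=c(p)>0$ with the following property. Let $R\in A$ be monic, let $n\in\mb{N}$ and let $\varepsilon>0$. Then for every sufficiently large $N$ there is a random function $\xi:\M_N\to\{-1,1\}$ such that:
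\begin{enumerate}
\item $\E_{f\in\M_N}|\mathbf{E}\,\xi(f)-c\,\mu(f)|\le\varepsilon$.
\item Let $z$ be a uniformly random multiple of $R$ in $\M_N$, independent of $\xi$. For every $B\subset A_{<N}$ with $|B|\le n$, the law of $(\xi(z+b))_{b\in B}$ is within $\varepsilon$ in total variation of the Haar measure on $\{-1,1\}^B$.
\end{enumerate}
\end{theorem}

\noindent The nilspace results of \cite{CGSS} are not used, and our lift is constructed arithmetically, as follows.

Sawin and Shusterman, building on work of Conrad, Conrad and Gross \cite{CCG}, showed that for odd $p$ the restriction of $\mu$ to a line $s\mapsto f+us^p$ is essentially a shifted Dirichlet character of modulus $uf'-u'f$. Their condition on $q$ comes from estimating short sums of all such characters. We use only the lines whose modulus has no large prime factor. On these, the differencing method of Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR} applies for every $q$. For each direction $u$ such lines fill a positive proportion of $\M_N$, and by varying $u$ we cover $\M_N$ almost evenly. The lift is obtained by choosing $u$ at random and rerandomizing $\mu$ away from these lines.

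To deduce Theorem \ref{thm:main}, we dilate the correlation by many polynomials of one and the same degree. Dilations were used for such problems by Tao \cite{Tao}, and dilations with many prime factors by Pilatte \cite{Pilatte}. The correlation becomes the inner product of $\mu$ with a function that can be approximately recovered from a sparse sample of the values of the $g_i$. This sampling argument is modelled on the lower bound of Katz and Trevisan for locally decodable codes \cite{KT}. A function of this kind has too few local patterns to correlate with $\xi$, and so it does not correlate with $\mu$.

Section \ref{sec:lines} describes $\mu$ on lines, and Section \ref{sec:lift} constructs the lift. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Throughout, $o(1)$ refers to $N\to\infty$, and implied constants may depend on $q$. We use the prime polynomial theorem in the form $j^{-1}\ge\sum_{\deg P=j}|P|^{-1}=j^{-1}(1+O(q^{-j/2}))$.

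\section{The M\"obius function on Frobenius lines}\label{sec:lines}

\noindent Put $\sigma=p$ if $p$ is odd, and $\sigma=4$ if $p=2$. Let
\[
L=\lfloor N/\sigma-\sqrt N\rfloor,\qquad \beta=\frac1{15p}.
\]
In this section $u$ is a fixed prime of $A$, and $N$ is large in terms of $u$.

\begin{defn}
A \emph{$u$-line} is a coset in $\M_N$ of the group $H_u=\{us^\sigma:s\in A_{<L}\}$. For $f\in A$ we put $W_u(f)=uf'-u'f$.
\end{defn}

\noindent The map $W_u$ is additive, and
\begin{equation}\label{eq:W}
W_u(f+ug)=W_u(f)+u^2g'.
\end{equation}
Hence $W_u$ is constant on each $u$-line. If $u\nmid f$ then $u\nmid W_u(f)$, and in particular $W_u(f)\ne0$. If $p=2$ then $W_u(f)=(uf)'$ is a square in $A$.

Let $\pi$ be a prime and let $\mb{F}=A/\pi A$. A \emph{Weil function modulo $\pi$} is a function $\theta:A\to\{-1,0,1\}$ that factors through $\mb{F}$ and has the following form. If $p$ is odd, then $\theta(x)=\pm\chi_{\mb{F}}(x+a)$, where $\chi_{\mb{F}}$ is the quadratic character and $a\in\mb{F}$. If $p=2$, then $\theta(x)=\pm\psi_{\mb{F}}(a'/(x+a))$ for $x\ne a$ and $\theta(a)=0$, where $\psi_{\mb{F}}=(-1)^{\Tr_{\mb{F}/\mb{F}_2}}$, $a\in\mb{F}$ and $a'\in\mb{F}^\times$. For $j\ge1$ and distinct $x_1,\ldots,x_j\in\mb{F}$ we have
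\begin{equation}\label{eq:weil}
\big|\E_{x\in\mb{F}}\,\theta(x+x_1)\cdots\theta(x+x_j)\big|\ll_j|\pi|^{-1/2}.
\end{equation}
This is Weil's bound \cite{Weil} for the quadratic character of a squarefree polynomial, or for an additive character of a non-constant rational function with simple poles (see \cite{MM}).

Part (i) of the next lemma is essentially in \cite{SS}. The use of $2$-adic lifts to prove periodicity in part (ii) follows \cite{CCG}.

\begin{lemma}\label{lem:factor}
Let $f\in\M_N$ with $u\nmid f$, and let $W=W_u(f)$. If $p=2$, assume that $\deg W\ge N-\sqrt N$. Then there are functions $\theta_P:A\to\{-1,0,1\}$, and a sign independent of $s$, such that
\begin{equation}\label{eq:factor}
\mu(f+us^\sigma)=\pm\prod_{P\mid W}\theta_P(s)\qquad\text{for all }s\in A_{<L},
\end{equation}
and the following holds.
\begin{enumerate}
\item If $p$ is odd, then $\theta_P$ is periodic modulo $P$. It is a Weil function modulo $P$ if $v_P(W)=1$.
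\item If $p=2$, then $\theta_P$ is periodic modulo $P^{v_P(W)}$. It is a Weil function modulo $P$ if $v_P(W)=2$ and $c_2\ne0$, where $\sum_ic_i(t-\rho)^i$ is the expansion of $f/u$ at a root $\rho$ of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f_s=f+us^\sigma$. For monic $F$ put $\Nm_F(G)=\prod_{F(x)=0}G(x)$, the roots being counted with multiplicity. Then $\disc F=\pm\Nm_F(F')$, and $\Nm_F(G)=\pm\Nm_G(F)$ if $G$ is monic, with signs depending only on the degrees. All signs below are independent of $s$.

(i) Let $\chi$ be the quadratic character of $\mb{F}_q$. Pellet's formula states that $\mu(f_s)=(-1)^N\chi(\disc f_s)$ (see \cite{Swan}). We have $W\equiv uf_s'\bmod f_s$, and $\Nm_{f_s}(u)=\pm\Nm_u(f)$ is a non-zero constant. Hence
\[
\mu(f_s)=\pm\chi(\Nm_{f_s}(W))=\pm\prod_{P\mid W}\chi(\Nm_P(f_s))^{v_P(W)}.
\]
Here $\chi\circ\Nm_P$ is the quadratic character of $A/PA$. In this field $u\neq0$ and $f_s=u(s+a)^p$, where $a^p=f/u$. This proves (i).

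(ii) Let $\mc{O}$ be the ring of integers of the unramified extension of $\mb{Q}_2$ with residue field $\mb{F}_q$. The character $1+4y\mapsto\psi_{\mb{F}_q}(y\bmod2)$ of $1+4\mc{O}$ is trivial exactly on the elements that are squares in $\mc{O}$. It therefore extends to a character $\chi:\mc{O}^\times\to\{-1,1\}$. We put $\chi=0$ on $2\mc{O}$, so that $\chi$ is multiplicative and factors through $\mc{O}/8\mc{O}$.

Let $F\in\mc{O}[t]$ be monic of degree $N$, with reduction $\bar F$. If $\bar F$ is squarefree, then by Swan's theorem \cite{Swan} we have $\mu(\bar F)=(-1)^N$ if and only if $\disc F$ is a square. Moreover $\disc F$ is congruent modulo $4$ to the square of $\prod_{i<j}(x_i+x_j)\in\mc{O}$, where the $x_i$ are the roots of $F$. It follows that $\mu(\bar F)=(-1)^N\chi(\disc F)$. If $\bar F$ is not squarefree then both sides of this formula vanish.

Lift $f,u,s$ to polynomials $F,U,S\in\mc{O}[t]$ of the same degrees, with $F$ and $U$ monic. Put $F_S=F+US^4$ and $\widetilde W=UF'-U'F$. Then
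\[
\widetilde W=UF_S'-U'F_S-4U^2S^3S'.
\]
Suppose that $f_s$ is squarefree. At each root of $F_S$ the value of $F_S'$ is a unit, and $\widetilde W=UF_S'\,(1-4US^3S'/F_S')$. The sum of $US^3S'/F_S'$ over these roots is $0$ by Lagrange interpolation, since $\deg(US^3S')\le N-2$. Thus $\Nm_{F_S}(\widetilde W)\equiv\pm\Nm_U(F)\disc F_S\bmod8$, where $\Nm_U(F)$ is a unit. We conclude that
\begin{equation}\label{eq:swan}
\mu(f_s)=\pm\chi\big(\Nm_{F_S}(\widetilde W)\big).
\end{equation}
If $f_s$ is not squarefree then it shares a root with $W$, so \eqref{eq:swan} still holds.

By Hensel's lemma, $\widetilde W$ is a unit of $\mc{O}$ times $(1+2V)\prod_{P\mid W}G_P$. Here $G_P$ is monic with reduction $P^{v_P(W)}$, and $V\in\mc{O}[t]$ has degree at most $e:=\sqrt N+\deg u$. If the $x_i$ are the roots of $F_S$, then
\[
\Nm_{F_S}(1+2V)\equiv1+2\sum_iV(x_i)+4\sum_{i<j}V(x_i)V(x_j)\pmod8 .
\]
The right side is a symmetric polynomial of degree at most $2e$ in the roots. So it depends only on the coefficients of $F_S$ in degrees at least $N-2e$, and these do not depend on $s\in A_{<L}$. This gives \eqref{eq:factor} with $\theta_P(s)=\chi(\Nm_{G_P}(F+US^4))$. Since $(S+2T)^4\equiv S^4\bmod8$ for all $T\in\mc{O}[t]$, this value depends only on $s$ modulo $P^{v_P(W)}$.

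It remains to compute $\theta_P$ when $v_P(W)=2$. Let $\mc{O}'$ be the unramified extension of $\mc{O}$ with residue field $\mb{F}=\mb{F}_q(\rho)$. Let $\chi'$ be the composition of $\chi$ with the norm from $\mc{O}'$ to $\mc{O}$. It is trivial on squares of units, and $\chi'(1+4y)=\psi_{\mb{F}}(y\bmod2)$. Put $x=t-\tilde\rho$, where $\tilde\rho\in\mc{O}'$ lifts $\rho$. Then $G_P$ is the product of the Galois conjugates of a polynomial $G=x^2+2bx+2b'$ with $b,b'\in\mc{O}'$. The ring $\mc{R}=\mc{O}'[[x]]/(G)$ has basis $1,x$ over $\mc{O}'$, and $U$ is a unit in it. Writing $F/U+S^4=Y_0+Y_1x$ in $\mc{R}$ and taking norms, we get
\[
\theta_P(s)=\pm\chi'\big(Y_0^2-2bY_0Y_1+2b'Y_1^2\big),\qquad Y_0\bmod2=c_0+s(\rho)^4.
\]
Expand $F/U=\sum_iC_ix^i$, so that $C_i$ reduces to $c_i$. Since $(f/u)'=W/u^2$ vanishes to order exactly $2$ at $\rho$, we have $c_3\ne0$. In $\mc{R}/4\mc{R}$ we have $x^2=2bx+2b'$, $x^3=2b'x$ and $x^4=0$. The series $(F/U)'=\widetilde W/U^2$ is zero in $\mc{R}$, and its two coordinates give
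\[
C_1+2b'C_3\equiv0,\qquad 2C_2+2bC_3\equiv0\pmod4.
\]
In particular $b$ reduces to $c_2/c_3$. Next, $S^2\in\mc{O}'+2\mc{R}$, so $S^4\in\mc{O}'+4\mc{R}$. Hence $Y_1\equiv C_1+2bC_2+2b'C_3\equiv2bC_2\bmod4$, and the argument of $\chi'$ above is congruent to $Y_0^2+4b^2C_2Y_0$ modulo $8$. Therefore $\theta_P(s)=0$ if $s(\rho)^4=c_0$, and otherwise
\[
\theta_P(s)=\pm\psi_{\mb{F}}\Big(\frac{c_2^3\,c_3^{-2}}{c_0+s(\rho)^4}\Big).
\]
Every element of $\mb{F}$ is a fourth power and $\psi_{\mb{F}}(y^4)=\psi_{\mb{F}}(y)$, so this is a Weil function if $c_2\ne0$.
\end{proof}

\begin{defn}
A $u$-line $f+H_u$ is \emph{good} if $W=W_u(f)\ne0$ and \eqref{eq:factor} holds for some functions $\theta_P:A\to\{-1,0,1\}$ with the following two properties. First, each $\theta_P$ is periodic modulo a power of $P$ that divides $W$ and has degree at most $L-\sqrt N$. Second, for some prime $\pi\mid W$ with $\beta N\le\deg\pi\le L$, the function $\theta_\pi$ is a Weil function modulo $\pi$.
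\end{defn}

\noindent This does not depend on the choice of $f$ in the line. The shifts of $\mu$ are uncorrelated once they are restricted to good lines.

\begin{proposition}\label{prop:indep}
Fix $u$, a monic $R\in A$ and $n\in\mb{N}$. Let $w:\M_N\to[0,1]$ be constant on $u$-lines and supported on good ones. Let $B\subset A_{<N}$ satisfy $1\le|B|\le n$, and suppose that $W_u(b-b')\ne0$ for all distinct $b,b'\in B$. Then, uniformly in $w$ and $B$,
\[
\E_{f\in\M_N}\,1_{R\mid f}\prod_{b\in B}w(f+b)\mu(f+b)=o(1).
\]
\end{proposition}

\begin{proof}
Fix $b_0\in B$. There are $O_n(1)$ primes of degree at least $\beta N$ that divide $W_u(b-b_0)$ for some $b\in B\setminus\{b_0\}$. Adding $uty^p$ to $f$, with $y\in A_{<L}$, adds $u^2y^p$ to $W_u(f+b_0)$. So each of these primes divides $W_u(f+b_0)$ for a proportion at most $\max(q^{-L},q^{-\beta N})$ of all $f$. We discard the lines $f+H_u$ on which this happens.

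Consider a remaining line for which all the lines $f+b+H_u$ are good. As $w$ is constant on lines, it suffices to show that
\[
I:=\E_{s\in A_{<L}}\,1_{R\mid f+us^\sigma}\prod_{b\in B}\mu(f+b+us^\sigma)=o(1).
\]
Let $\pi$ and $\theta_\pi$ be the prime and the Weil function belonging to the good line $f+b_0+H_u$. By the first paragraph, $\pi\nmid W_u(f+b)$ for $b\ne b_0$. Also $\pi\nmid R$ for large $N$. So the summand is $\theta_\pi(s)$ times a product of real $1$-bounded periodic functions with periods coprime to $\pi$. Each period has degree at most $L-\sqrt N$, and the sum of the degrees is $O_n(N)$. We repeatedly merge two factors whose periods both have degree at most $(L-\sqrt N)/2$. This leaves $r=O_n(1)$ factors, with periods $D_1,\ldots,D_r$ coprime to $\pi$ and of degree at most $L-\sqrt N$.

The $j$-th factor is invariant under the group $K_j=D_jA\cap A_{<L}$. Applying the Cauchy--Schwarz inequality once for each $j$ removes these factors, and gives
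\[
|I|^{2^r}\le\E_{y_1\in K_1,\ldots,y_r\in K_r}\ \E_{s\in A_{<L}}\prod_{v\in\{0,1\}^r}\theta_\pi(s+v_1y_1+\cdots+v_ry_r).
\]
Each $y_j$ lies in any given class modulo $\pi$ with probability at most $\max(q^{-\sqrt N},|\pi|^{-1})$. Hence the $2^r$ shifts are distinct modulo $\pi$ with probability $1-o(1)$. Since $\deg\pi\le L$, the variable $s$ is uniform modulo $\pi$, and \eqref{eq:weil} completes the proof.
\end{proof}

\section{Lifting the M\"obius function to the full shift}\label{sec:lift}

\noindent We first show that good lines are plentiful, and that this remains true inside the cosets of certain large subgroups. Fix a prime $u$ and a non-zero $Q\in A$, and put
\begin{equation}\label{eq:H}
H=\{Q^\sigma g:\deg g<N-N^{2/3}\},\qquad\vartheta=1-1/p.
\end{equation}
The next lemma says that $W_u$ has level of distribution $\vartheta$ on every coset of $H$.

\begin{lemma}\label{lem:level}
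Fix $u$, $Q$ and $\zeta>0$. Let $f$ be uniformly random in a coset of $H$ in $\M_N$, and let $W=W_u(f)$. Then, uniformly in the coset,
\[
\sum_D\big|\mb{P}(W\ne0\text{ and }D\mid W)-|D|^{-1}\big|=o(1).
\]
The sum is over squarefree monic $D\ne1$ with $\deg D\le(\vartheta-\zeta)N$ whose prime factors all have degree at least $\zeta N$.
\end{lemma}

\begin{proof}
The space $\Lambda_j=\{g':g\in A_{<pj}\}$ has dimension $(p-1)j$ over $\mb{F}_q$. Let $n=\lfloor(N-2N^{2/3})/p\rfloor$, so that $H\supset Q^\sigma uA_{<pn}$. By \eqref{eq:W}, the law of $W$ is invariant under translation by $Q^\sigma u^2\Lambda_n$. In particular $\mb{P}(W=0)\le q^{-\vartheta N+o(N)}$. This is $o(1)$ even after summing over $D$, so we may drop the condition $W\ne0$.

For large $N$, every $D$ in the sum is coprime to $Qu$. Let $r_j$ be the dimension of the image of $\Lambda_j$ in $A/DA$. If $r_n=\deg D$, then $\mb{P}(D\mid W)=|D|^{-1}$. Otherwise we call $D$ exceptional. In that case both $\mb{P}(D\mid W)$ and $|D|^{-1}$ lie in $[0,q^{-r_n}]$.

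The space $\Lambda_{i+1}$ contains $1$, $\Lambda_i$ and $t^p\Lambda_i$. So if $r_{i+1}=r_i$, then the image of $\Lambda_i$ contains the image of $\mb{F}_q[t^p]$. The latter is all of $A/DA$, because the $p$-th power map is bijective on a product of finite fields. Thus $r_0<r_1<\cdots<r_n$ if $D$ is exceptional.

Let $j=j(D)$ be the largest integer such that $\Lambda_j$ injects into $A/DA$. Then $j\le\deg D/(p-1)\le n-\zeta N/p$. For exceptional $D$ we get $r_n\ge(p-1)j+(n-j)$. On the other hand, $D$ divides a non-zero element of $\Lambda_{j+1}$, and each such element has at most $2^{1/\zeta}$ divisors of the kind considered. So at most $2^{1/\zeta}q^{(p-1)(j+1)}$ moduli $D$ have a given value of $j$. The exceptional moduli therefore contribute at most
\[
2^{1/\zeta}\sum_{0\le j\le n-\zeta N/p}q^{p-1-(n-j)}=o(1).\qedhere
\]
\end{proof}

\noindent For odd $p$, a divisor of degree close to $\vartheta N$ leaves a cofactor of degree slightly more than $N/p$, which just fails to be small enough. We close this gap with a simple sieve. A similar borderline case occurs for smooth values of polynomials in \cite{DMT}.

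\begin{proposition}\label{prop:dense}
There is $c=c(p)\in(0,1)$ such that, for fixed $u$ and $Q$ and all large $N$, there is a union of $u$-lines $E_u\subset\M_N$ with the following properties. It has density at least $c$ in every coset of $H$ in $\M_N$, and the lines in $E_u$ that are not good cover a proportion at most $|u|^{-1}+o(1)$ of $\M_N$.
\end{proposition}

\begin{proof}
Let $\zeta\in(0,\beta/10)$ be a constant, to be chosen in terms of $p$. Let $r=10(p-1)$, so that $\vartheta=3r\beta/2$. Let $\mc{E}$ be the set of products $D$ of $r$ distinct primes, each with degree in $[\beta N,2\beta N]$, such that
\[
(\vartheta-2\zeta)N\le\deg D\le(\vartheta-\zeta)N.
\]
We can choose the first $r-1$ degrees freely within $\beta N/(4r)$ of $3\beta N/2$, and then there are $\gg\zeta N$ choices for the last. Hence $\sum_{D\in\mc{E}}|D|^{-1}\gg_p\zeta$ for large $N$. Let $E_u$ be the set of $f\in\M_N$ for which $W=W_u(f)$ is non-zero, has a divisor in $\mc{E}$, and has no prime factor of degree greater than $(1/p-\zeta)N$.

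Let $f$ be uniform in a coset of $H$. A non-zero polynomial of degree at most $2N$ has at most $2^{30p}$ divisors in $\mc{E}$. By Lemma \ref{lem:level}, there is therefore $c_1=c_1(p)>0$ such that
\begin{equation}\label{eq:lower}
\mb{P}(W\ne0\text{ and }W\text{ has a divisor }D\in\mc{E})\ge c_1\zeta
\end{equation}
for large $N$. If $p=2$ then $W$ is a square, so on this event $W=D^2W_1$ with $\deg W_1\le5\zeta N$. Hence $f\in E_u$.

Let $p$ be odd, and suppose that the event in \eqref{eq:lower} occurs but $f\notin E_u$. Then $W=DPW_1$, where $\deg W_1\le4\zeta N$ and $P$ is a prime with $(1/p-\zeta)N<\deg P\le(1/p+3\zeta)N$. Let $\nu(W)$ be the number of primes $P_1\mid W$ with $4\zeta N<\deg P_1<\beta N$, and let $\Sigma=\log(\beta/(4\zeta))+o(1)$ be the sum of $|P_1|^{-1}$ over all primes in that range. In the present case $\nu(W)=0$. So the probability of this case is at most
\[
\sum_P\E_f\,1_{W\ne0,\ P\mid W}\Big(1-\frac{\nu(W)}{\Sigma}\Big)^2,
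\]
where $P$ runs over the range above. On expanding the square, the moduli that appear have degree at most $(1/p+3\zeta+2\beta)N\le(\vartheta-\zeta)N$, since $p\ge3$. By Lemma \ref{lem:level} we may thus compute, up to $o(1)$, as if divisibility by distinct primes were independent. In that model $\nu$ has mean $\Sigma$ and variance at most $\Sigma$. The sum is therefore at most
\[
\frac1\Sigma\sum_P\frac1{|P|}+o(1)\ll_p\frac{\zeta}{\log(\beta/(4\zeta))}.
\]
We fix $\zeta$ so small that this is at most $c_1\zeta/2$. The first claim follows with $c=c_1\zeta/2$.

For the second claim, discard the lines on which $u\mid f$. They cover a proportion $|u|^{-1}$ of $\M_N$. Let $f\in E_u$ lie on a remaining line, and let $D\in\mc{E}$ divide $W$. If $p$ is odd then $\deg D^2>\deg W$, so some prime $\pi\mid D$ has $v_\pi(W)=1$. The line is then good by Lemma \ref{lem:factor}(i).

Let $p=2$. Since $W=D^2W_1$ with $\deg W_1<\beta N$, every prime power dividing $W$ has degree at most $4\beta N\le L-\sqrt N$, and $v_\pi(W)=2$ for each prime $\pi\mid D$. Choose one such $\pi$, and a root $\rho$ of it, depending only on $W$. By Lemma \ref{lem:factor}(ii), the line is good unless $\deg W<N-\sqrt N$ or $c_2=0$. The first condition confines $f$ to one coset of $\{g\in A_{<N}:\deg W_u(g)<N-\sqrt N\}$, and the index of this subgroup tends to infinity by \eqref{eq:W}. For the second, add $ut^2y^4$ to $f$, with $y\in A_{<L}$. This leaves $W$ unchanged and adds $y(\rho)^4$ to $c_2$, so $c_2$ vanishes for a proportion $|\pi|^{-1}$ of all $y$. Both conditions therefore exclude only a proportion $o(1)$ of $\M_N$.
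\end{proof}

\noindent Next we vary the direction. The important point in the following statement is that $c$ does not depend on the number of directions.

\begin{proposition}\label{prop:cover}
Let $c$ be as in Proposition \ref{prop:dense}. For every integer $J\ge\sigma$ there is a set $\mc{U}$ of $J$ primes with the following property. For all large $N$ there are functions $w_u:\M_N\to[0,1]$, $u\in\mc{U}$, each constant on $u$-lines and supported on good ones, such that
\[
\E_{f\in\M_N}\big|\E_{u\in\mc{U}}\,w_u(f)-c\big|\le\sqrt{\sigma/J}+1/J+o(1).
\]
\end{proposition}

\begin{proof}
The field $K=\mb{F}_q(t)$ has dimension $\sigma$ over its subfield $K^\sigma=\mb{F}_q(t^\sigma)$ of $\sigma$-th powers. Polynomials whose degrees are pairwise incongruent modulo $\sigma$ are linearly independent over $K^\sigma$. So the degrees of the polynomials in a proper $K^\sigma$-subspace omit a class modulo $\sigma$, and such a subspace contains at most $q^{(1-1/\sigma)n+1}$ elements of $A_{<n}$. Hence any finite union of proper subspaces omits infinitely many primes. We can therefore choose $\mc{U}$ greedily so that any $\sigma$ of its elements form a basis of $K$ over $K^\sigma$, and $|u|\ge J$ for all $u\in\mc{U}$.

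The ring $A$ is free over $\mb{F}_q[t^\sigma]$ with basis $1,t,\ldots,t^{\sigma-1}$. Let $Q^\sigma$ be the product of the determinants, in this basis, of the $\sigma$-element subsets of $\mc{U}$. Let $u_1,\ldots,u_\sigma\in\mc{U}$ be distinct. By Cramer's rule, for every $g\in A$ we can write $Q^\sigma g=\sum_iu_is_i^\sigma$ with $s_i\in A$ and $\sigma\deg s_i\le\deg g+O_{\mc{U}}(1)$. Thus, for large $N$, the group $H$ in \eqref{eq:H} satisfies
\begin{equation}\label{eq:span}
H\subset H_{u_1}+\cdots+H_{u_\sigma}.
\end{equation}

With $E_u$ as in Proposition \ref{prop:dense}, define
\[
w_u^0(f)=\frac{c\,1_{E_u}(f)}{\E_{h\in H}1_{E_u}(f+h)}.
\]
This function takes values in $[0,1]$, is invariant under $H_u$, and has mean $c$ on each coset of $H$. Identify $\M_N$ with the group $A_{<N}$ by a translation. The Fourier transform of $w_u^0-c$ is then supported on characters that are trivial on $H_u$ and non-trivial on $H$. By \eqref{eq:span}, any given character has this property for fewer than $\sigma$ elements $u\in\mc{U}$. Parseval's identity and the Cauchy--Schwarz inequality now give
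\[
\E_f\Big|\sum_{u\in\mc{U}}(w_u^0(f)-c)\Big|^2\le\sigma\sum_{u\in\mc{U}}\E_f|w_u^0(f)-c|^2\le\sigma J.
\]
Finally, let $w_u$ be $w_u^0$ on good $u$-lines and $0$ elsewhere. Then $\E_f|w_u-w_u^0|\le1/J+o(1)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Take $J$ large in terms of $n$ and $\varepsilon$, and apply Proposition \ref{prop:cover}. Choose $u\in\mc{U}$ uniformly at random. Given $u$, let the values $\xi(f)$ be independent signs with means $w_u(f)\mu(f)$. Then $\mathbf{E}\,\xi(f)=\mu(f)\,\E_uw_u(f)$, which gives (i).

For (ii), we evaluate the non-trivial characters of $\{-1,1\}^B$. If $B'\subset B$ is non-empty, then
\[
\E_z\,\mathbf{E}\prod_{b\in B'}\xi(z+b)=\E_{u\in\mc{U}}\,\E_z\prod_{b\in B'}w_u(z+b)\mu(z+b).
\]
If $b\ne b'$ and $W_u(b-b')=0$, then $(b-b')/u$ is a $p$-th power in $K$. For given $b$ and $b'$ this holds for at most one prime $u$. So Proposition \ref{prop:indep} applies to all but at most $n^2$ elements of $\mc{U}$, and the average above has modulus at most $n^2/J+o(1)$. By Fourier inversion, the distance in (ii) is at most $2^n(n^2/J+o(1))$, uniformly in $B$.
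\end{proof}

\noindent Projecting back to $\mu$ yields the inequality that we shall use.

\begin{corollary}\label{cor:max}
Fix a monic $R\in A$, $n\in\mb{N}$ and $\Delta>0$. Let $B$ be a group with $A_{<\deg R}\subset B\subset A_{<N}$ and $|B|\le n$. Let $\mc{F}$ be a finite non-empty set of functions $\varphi:B\to[-\Delta,\Delta]$, each satisfying $\E_{b\in B}\varphi(b)^2\le M$. Then, uniformly in $B$ and $\mc{F}$,
\[
\E_{z\in\M_N,\,R\mid z}\ \max_{\varphi\in\mc{F}}\ \E_{b\in B}\,\mu(z+b)\varphi(b)\le\frac1c\sqrt{\frac{2M\log|\mc{F}|}{|B|}}+o(1).
\]
\end{corollary}

\begin{proof}
For $X\in\mb{R}^B$ put $\Psi(X)=\max_{\varphi\in\mc{F}}\E_bX(b)\varphi(b)$. This function is convex and positively homogeneous, and $|\Psi(X)-\Psi(X')|\le\Delta\,\E_b|X(b)-X'(b)|$. Since $B\supset A_{<\deg R}$, the sum $z+b$ is uniform on $\M_N$. Let $X$ be uniform on $\{-1,1\}^B$. Theorem \ref{thm:lift}(i), Jensen's inequality and Theorem \ref{thm:lift}(ii) give, for any $\varepsilon>0$ and large $N$,
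\[
c\,\E_z\Psi(\mu(z+\cdot))\le\E_z\,\mathbf{E}\,\Psi(\xi(z+\cdot))+\Delta\varepsilon\le\mathbf{E}\,\Psi(X)+3\Delta\varepsilon.
\]
For $y>0$, the inequality $\cosh x\le e^{x^2/2}$ gives
\[
\exp(y\,\mathbf{E}\,\Psi(X))\le\sum_{\varphi\in\mc{F}}\mathbf{E}\exp\big(y\,\E_bX(b)\varphi(b)\big)\le|\mc{F}|\exp\Big(\frac{y^2M}{2|B|}\Big).
\]
Optimizing in $y$ completes the proof.
\end{proof}

\section{Proving the main result}\label{sec:main}

\noindent Let $g_i,a_i,h_i$ be as in Theorem \ref{thm:main}, and let $\Gamma$ denote the average in \eqref{eq:main}. In this section implied constants depend only on $q$, $k$ and $\alpha$.

We may assume that $|g_i(P)|=1$ for every prime $P$, by a device from \cite{Tao}. Replace the values $g_i(P)$ by independent random variables of modulus $1$ with means $g_i(P)$, keeping the values at constants and at higher prime powers. The correlation of the resulting multiplicative functions has expectation $\Gamma$, and the bound we seek is uniform in the functions.

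Let $T>\alpha$ be a large integer, which stays fixed as $N\to\infty$. Let $R$ be the product of all primes with degree in $(T,T^2]$. Let $\mc{D}$ be the set of products of exactly one prime of each degree in $(T,T^2]$. All elements of $\mc{D}$ have the same degree $m>\alpha$, and this is why no averaging over $N$ will be needed. Put
\[
\ell=\sum_{P\mid R}\frac1{|P|}=\log T+O(1),\qquad\Delta_\pm=2^{\ell\pm\ell^{2/3}},\qquad\delta=\frac{|\mc{D}|}{q^m}.
\]
Let $\tau(x)$ be the number of $d\in\mc{D}$ dividing $x$, and let $\kappa(x)$ be the indicator of the condition $\Delta_-\le\tau(x)\le\Delta_+$. Both functions are periodic modulo $R$, and $\tau$ has mean $\delta$. We assume that $N\ge\deg R$.

The first ingredient moves the correlation to degree $N+m$.

\begin{lemma}\label{lem:dilate}
There are complex numbers $\gamma(d)$ of modulus $1$ such that the function
\[
\phi(x)=\kappa(x)\operatorname{Re}\sum_{d\in\mc{D},\ d\mid x}\gamma(d)\prod_{i=1}^k(\kappa g_i)(a_ix+h_id)
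\]
satisfies $|\Gamma|=\delta^{-1}\,\E_{x\in\M_{N+m}}\mu(x)\phi(x)+O(\ell^{-1/3})$.
\end{lemma}

\begin{proof}
Fix $d\in\mc{D}$, and let $y$ be uniform modulo $R$. The events $P\mid y$, for $P\mid R$, are independent. Let $\omega(y)$ be the number of them that occur. With probability $1-O(1/T)$, the residue $y$ is coprime to $d$ and is not divisible by two distinct prime factors of $R$ of the same degree. In that case $\tau(dy)=2^{\omega(y)}$. By Chebyshev's inequality, $|\omega(y)-\ell|\le\ell^{2/3}$ with probability at least $1-\ell^{-1/3}$. So with probability $1-O(\ell^{-1/3})$ we have $(y,d)=1$ and $\kappa(dy)=1$.

For $f$ uniform in $\M_N$, each of $f$ and $a_if+h_i$ is uniform modulo $R$, since $\deg a_i\le T$. By multiplicativity,
\[
\E_{f\in\M_N}(\kappa\mu)(df)\prod_i(\kappa g_i)(a_idf+h_id)=\mu(d)g_1(d)\cdots g_k(d)\,\Gamma+O(\ell^{-1/3}).
\]
Choose $\gamma(d)$ so that the main term on the right becomes $|\Gamma|$ when multiplied by $\gamma(d)$. Now take real parts, average over $d$, and put $x=df$.
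\end{proof}

\noindent The second ingredient shows that $\phi$ has few patterns on the cosets of a suitable group. Put
\[
B=A_{<\deg R}+\sum_{i=1}^kh_iA_{<m-\alpha},\qquad B^+=A_{<\deg R+\alpha}+\sum_{i=1}^kh_iA_{<m+1}.
\]
Then $B\subset A_{<N+m}$, and $|B|\le|R|q^{km}$ is bounded independently of $N$ and the $h_i$. We have $|B^+|\le q^{(k+1)(\alpha+1)}|B|$, and $a_ib+h_id\in B^+$ for all $b\in B$ and $d\in\mc{D}$. Both groups are equidistributed modulo $R$. Hence $\E_{b\in B}\tau(b)=\delta$, and the set $V=\{v\in B^+:\kappa(v)=1\}$ satisfies
\begin{equation}\label{eq:V}
|V|\le\delta|B^+|/\Delta_-\ll\delta|B|/\Delta_-.
\end{equation}

\begin{lemma}\label{lem:sample}
Let $0<\eta<1$. There is a finite set $\mc{F}$ of functions $\varphi:B\to\mb{R}$ with $|\varphi|\le\kappa\tau$, such that $\log|\mc{F}|\ll\eta^{1/2}|V|$ and, for every multiple $z$ of $R$,
\[
\min_{\varphi\in\mc{F}}\ \E_{b\in B}|\phi(z+b)-\varphi(b)|\ll\delta\,\eta^{-k/2}\Delta_-^{-1/2}.
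\]
\end{lemma}

\begin{proof}
For a tuple $Y=(Y_1,\ldots,Y_k)$ of functions $B^+\to\mb{C}$ supported on $V$, define
\[
\Phi_Y(b)=\kappa(b)\operatorname{Re}\sum_{d\in\mc{D},\ d\mid b}\gamma(d)\prod_{i=1}^kY_i(a_ib+h_id)\qquad(b\in B).
\]
Call $Y$ \emph{sparse} if at most $3\eta k|V|$ of the values $Y_i(v)$ are non-zero, and each of these is one of the four numbers $\eta^{-1}(\pm1\pm\sqrt{-1})$. The number of sparse tuples is
\[
\sum_{j\le3\eta k|V|}\binom{k|V|}{j}4^j\le\eta^{-3\eta k|V|}(1+4\eta)^{k|V|}=\exp\big(O(\eta^{1/2}|V|)\big).
\]
Let $\mc{F}$ consist of the functions $\Phi_Y$ with $Y$ sparse, truncated at each $b$ to the interval $[-\kappa(b)\tau(b),\kappa(b)\tau(b)]$. This set does not depend on $z$.

Let $R\mid z$. Then $\phi(z+b)=\Phi_{Y^z}(b)$, where $Y^z_i(v)=\kappa(v)g_i(a_iz+v)$. Every complex number of modulus at most $1$ is a convex combination of the four numbers $\pm1\pm\sqrt{-1}$. So we can choose independent random variables $Y_i(v)$, for $1\le i\le k$ and $v\in V$, with means $Y_i^z(v)$, each of which is $0$ with probability $1-\eta$ and is otherwise of the form $\eta^{-1}(\pm1\pm\sqrt{-1})$. Note that $\mathbf{E}|Y_i(v)|^2=2/\eta$.

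Fix $b\in B$. Since $h_i\ne0$, the points $a_ib+h_id$ are distinct for distinct $d$. So the terms of the sum defining $\Phi_Y(b)$ are independent, and each is a product of independent factors. Thus $\Phi_Y(b)$ has mean $\phi(z+b)$ and variance at most $\kappa(b)\tau(b)(2/\eta)^k$. It follows that
\[
\mathbf{E}\,\E_{b\in B}|\Phi_Y(b)-\phi(z+b)|\le(2/\eta)^{k/2}\,\E_{b\in B}\,\kappa(b)\tau(b)^{1/2}\le(2/\eta)^{k/2}\,\delta\,\Delta_-^{-1/2}.
\]
By Markov's inequality, the average over $b$ is at most three times this bound with probability at least $2/3$. Likewise, $Y$ is sparse with probability at least $2/3$. So some $Y$ has both properties. Truncation does not increase the error, because $|\phi(z+b)|\le\kappa(b)\tau(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $z$ be a uniformly random multiple of $R$ in $\M_{N+m}$, and let $b$ be uniform in $B$. Then $z+b$ is uniform in $\M_{N+m}$, so Lemmas \ref{lem:dilate} and \ref{lem:sample} give
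\[
|\Gamma|\le\delta^{-1}\,\E_z\max_{\varphi\in\mc{F}}\E_{b\in B}\,\mu(z+b)\varphi(b)+O\big(\ell^{-1/3}+\eta^{-k/2}\Delta_-^{-1/2}\big).
\]
Every $\varphi\in\mc{F}$ satisfies $|\varphi|\le\Delta_+$ and $\E_b\varphi(b)^2\le\delta\Delta_+$. By \eqref{eq:V} we have $\log|\mc{F}|\ll\eta^{1/2}\delta|B|/\Delta_-$. We apply Corollary \ref{cor:max} in degree $N+m$, and obtain
\[
\limsup_{N\to\infty}\ \sup_{g_i,a_i,h_i}|\Gamma|\ \ll\ \eta^{1/4}(\Delta_+/\Delta_-)^{1/2}+\eta^{-k/2}\Delta_-^{-1/2}+\ell^{-1/3}.
\]
With $\eta=2^{-\ell/(2k)}$, the right side is
\[
2^{-\ell/(8k)+\ell^{2/3}}+2^{-\ell/4+\ell^{2/3}/2}+\ell^{-1/3},
\]
which tends to $0$ as $T\to\infty$. This proves \eqref{eq:main}.

For the Liouville function we use the identity $\lambda(f)=\sum_{y^2\mid f}\mu(f/y^2)$, where $y$ runs over monic polynomials. For any $j\in\mb{N}$, the terms with $\deg y>j$ contribute at most $\sum_{\deg y>j}|y|^{-2}\le q^{-j}$ to the correlation. Each of the finitely many other $y$ contributes
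\[
|y|^{-2}\,\E_{f\in\M_{N-2\deg y}}\,\mu(f)\prod_ig_i(a_iy^2f+h_i).
\]
This is uniformly $o(1)$ by \eqref{eq:main}, with $\alpha+2j$ in place of $\alpha$. Letting $j\to\infty$ completes the proof.
\end{proof}

\section{Final remarks and open questions}

\noindent The lift also gives the analogue over $\mb{F}_q[t]$ of Sarnak's conjecture on M\"obius disjointness.

\begin{corollary}
Let $A$ act by homeomorphisms on a compact metric space $X$, with zero topological entropy, and let $F\in C(X,\mb{C})$. Then $\E_{f\in\M_N}\mu(f)F(f\cdot x)\to0$ uniformly in $x\in X$.
\end{corollary}

\begin{proof}
We may assume that $F$ takes values in $[-1,1]$. Let $\varepsilon>0$. Since the entropy is zero, there are a group $B=A_{<n}$ and a set $\mc{F}$ of at most $\exp(\varepsilon^2|B|)$ functions $B\to[-1,1]$, such that every function $b\mapsto\pm F(b\cdot x)$ is uniformly within $\varepsilon$ of a member of $\mc{F}$. By Corollary \ref{cor:max} with $R=1$, the average has modulus at most $\varepsilon+\sqrt2\,\varepsilon/c+o(1)$.
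\end{proof}

\noindent Theorem \ref{thm:main} is qualitative. For the fields that they treat, Sawin and Shusterman obtain a power saving and allow larger shifts. Their proof of the twin prime conjecture for such fields uses quantitative estimates that our method does not provide.

\begin{question}
For every $q$ and $k$, is there $c'>0$ such that the averages in Conjecture \ref{conj:chowla} are $O(q^{-c'N})$?
\end{question}

\noindent Finally, the proof of \eqref{eq:main} uses only that $\mu$ is multiplicative, is bounded, has modulus $1$ on primes, and satisfies Corollary \ref{cor:max}. Our construction of the lift, in contrast, depends on the discriminant. Further cases of Elliott's conjecture would follow from other constructions.

\begin{question}
Which multiplicative functions $A\to\{-1,1\}$ admit a lift as in Theorem \ref{thm:lift}?
\end{question}

\end{document}
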